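\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bU}{\mathbf U}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bE}{\mathbf E}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Lie}{\operatorname{Lie}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Baum-Connes over arbitrary local fields]{The Baum-Connes conjecture for linear algebraic groups over arbitrary local fields and their extensions}
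\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chabert, Echterhoff and Nest proved the Baum-Connes conjecture with coefficients in the compact operators for every second countable locally compact group $G$ such that $G/G_0$ satisfies the conjecture with arbitrary coefficients. We show that this assumption is needed only modulo normal subgroups of $G/G_0$ which come from linear algebraic groups over local fields. In particular, the conjecture with trivial or twisted coefficients holds for all linear algebraic groups over local fields of positive characteristic, and over the adeles of every global field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

The purpose of this paper is to prove the Baum-Connes conjecture for linear algebraic groups over local fields, with no restriction on the group or on the characteristic.

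\begin{thm}\label{thm-alg}
Let $\bH$ be a linear algebraic group over a local field $k$, and let $G=\bH(k)$. Then the assembly map
$$\mu:K_*^{\mathrm{top}}(G)\to K_*(C_r^*(G))$$
is an isomorphism. The same holds with coefficients in the algebra $\K$ of compact operators on a separable Hilbert space, for every action of $G$ on $\K$.
\end{thm}

With trivial coefficients this is due to Lafforgue \cite{Laf} for reductive groups. It is due to Chabert, Echterhoff and Nest \cite{CEN} in characteristic zero, the $p$-adic case being contained in the published version of their paper. The problem in positive characteristic was studied, and left open, by Echterhoff, Li and Nest \cite{ELN}. For certain groups with a Levi decomposition and with unipotent radical of class less than $p$, they reduced it to a twisted statement about stabilizers. This settled a number of examples, among them $k^n\rtimes\GL_n(k)$ and, for odd $p$, the Jacobi group. The preprint \cite{Sol} claimed the conjecture with arbitrary coefficients over non-archimedean fields, but its author has marked the proof as incomplete.

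We obtain Theorem \ref{thm-alg} from an extension of the main theorem of \cite{CEN}. Throughout, locally compact groups are second countable, $C^*$-algebras are separable, and $G_0$ is the identity component of $G$. We say that $G$ satisfies \emph{BC for $A$} if the assembly map $K_*^{\mathrm{top}}(G,A)\to K_*(A\rtimes_rG)$ is bijective. We say that $G$ satisfies \emph{BCC} if this holds for all $A$, and \emph{twisted BC} if it holds for all actions on $A=\K$, including $A=\CC$.

\begin{thm}\label{thm-main}
Let $G$ be a locally compact group. Suppose that $G/G_0$ has pairwise commuting closed normal subgroups $N_1,\dots,N_s$, $s\geq0$, such that
\begin{enumerate}
\item for each $i$ there is a continuous homomorphism $\bH_i(k_i)\to N_i$ with dense image, where $\bH_i$ is a linear algebraic group over a non-archimedean local field $k_i$;
\item the quotient of $G/G_0$ by the closure of $N_1\cdots N_s$ satisfies BCC.
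\end{enumerate}
Then $G$ satisfies twisted BC.
\end{thm}

The case $s=0$ is \cite[Theorem 1.2]{CEN}, and we use it in the proof. The fields $k_i$ may have different characteristics. Neither the action of $G$ on $N_i$ nor the twist is assumed to be algebraic. Condition (ii) holds whenever the quotient has the Haagerup property \cite{HK}. By contrast, the hypothesis of \cite[Theorem 1.2]{CEN} is not known even for $G/G_0=\SL_3(\QQ_p)$.

\begin{cor}\label{cor-adeles}
Let $\bH$ be a linear algebraic group over a global field with ring of adeles $\mathbb A$. Then $\bH(\mathbb A)$ satisfies twisted BC.
\end{cor}

For number fields and trivial coefficients this is \cite[Theorem 0.7]{CEO}.

We do not prove BCC for the groups of Theorem \ref{thm-alg}. That would imply the conjecture for $\SL_3(\ZZ)$ and $\SL_3(\FF_p[t])$, which to our knowledge is still open. We also note that counterexamples to the conjecture without coefficients have been announced for discrete groups \cite{OA}, so one cannot expect to omit condition (ii).

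As in \cite{CE,CEN,ELN}, the strategy is to remove the unipotent radical by the Mackey machine. In characteristic $p$ there is in general no Levi decomposition and no Kirillov correspondence, and the actions on twisted dual spaces need not be algebraic over $k$. We deal with this by passing, before each step, to a normal subgroup with amenable quotient which is generated by the contraction groups of a cocharacter. For such a subgroup the relevant actions turn out to be algebraic over $k^{p^m}$ for large $m$. These automatic algebraicity arguments are in the spirit of Borel and Tits \cite{BT}, and the use of coordinates over $k^{p^m}$ is familiar from the model theory of separably closed fields. The structure theory of Conrad, Gabber and Prasad \cite{CGP} and Lafforgue's theorem take care of what remains at the end.

In \S\ref{sec-prel} we reduce Theorem \ref{thm-main} to three propositions. The first, a form of the orbit method, is proved in \S\ref{sec-fields}. In \S\ref{sec-semi} we treat semi-simple normal subgroups. The second proposition contains the structure theory and is proved in \S\ref{sec-contr}. The third is the main induction, carried out in \S\ref{sec-general}. Applications are given in \S\ref{sec-appl}.

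\section{Preliminaries and first reductions}\label{sec-prel}

Homomorphisms of locally compact groups are continuous unless they are called abstract. If $N$ is a closed normal subgroup of $G$, a \emph{compact extension of $N$ in $G$} is the inverse image of a compact subgroup of $G/N$.

\begin{thm}[{\cite[Theorem 2.1]{CEO}}]\label{thm-ext}
Suppose that all compact extensions of $N$ in $G$ satisfy BC for the $G$-algebra $A$. Then $G$ satisfies BC for $A$ if and only if $G/N$ satisfies BC for $A\rtimes_rN$.
\end{thm}

Here, as usual, the twisted action on $A\rtimes_rN$ is replaced by a Morita equivalent action of $G/N$. Since amenable groups satisfy BCC \cite{HK}, we have the following consequences.
\begin{itemize}
\item[(E1)] If $N$ is amenable and $G/N$ satisfies BCC, then so does $G$.
\item[(E2)] If $G/N$ satisfies BCC and all compact extensions of $N$ in $G$ satisfy twisted BC, then $G$ satisfies twisted BC.
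\end{itemize}
An action of $G$ on $\K$ determines a central extension $G_\omega$ of $G$ by $\TT$. Theorem \ref{thm-ext} applied to $\TT\subseteq G_\omega$ gives, as in \cite[\S2]{CEN}:
\begin{itemize}
\item[(E3)] If $G_\omega$ satisfies BC for $\CC$, then $G$ satisfies BC for $\K$.
\end{itemize}
We write $N_\omega$ for the inverse image of $N$ in $G_\omega$. The spectrum of $\K\rtimes_rN$ is identified equivariantly with the part of the reduced dual of $N_\omega$ on which $\TT$ acts by a fixed faithful character.

Suppose that $g\in G$ centralizes a closed, topologically perfect subgroup $F$. Then the lifts of $g$ centralize $F_\omega$, because the commutator with a lift is a homomorphism $F\to\TT$. We shall use this without further comment.

Let $G$ act on a type I algebra with spectrum $X$. We call the action on $X$ \emph{regular} if every non-empty closed invariant subset has a non-empty relatively open invariant subset $Y$ such that $Y/G$ is Hausdorff and has finite covering dimension.

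\begin{prop}\label{prop-orbit}
\begin{enumerate}
\item Let an exact group $G$ act on a type I algebra $A$. If the action on $\widehat A$ is regular and all stabilizers satisfy twisted BC, then $G$ satisfies BC for $A$.
\item Let $G$ act on $\K$. Let $N$ be a closed normal subgroup such that $G/N$ is exact and all compact extensions of $N$ in $G$ satisfy BC for $\K$. Suppose that $\K\rtimes_rN$ is type I, that $G$ acts regularly on its spectrum $X$, and that $G_x/N$ satisfies twisted BC for all $x\in X$. Then $G$ satisfies BC for $\K$.
\end{enumerate}
\end{prop}

We next introduce the groups on which the induction runs.

\begin{defn}
A closed normal subgroup $F$ of a locally compact group $L$ is a \emph{core} of $L$ if $L/F$ is amenable and every homomorphism from $F$ to an amenable locally compact group is trivial.
\end{defn}

A core is unique, and hence invariant under all automorphisms of $L$. Let $F$ be the core of $L$. Then $F$ is also the core of every closed subgroup between $F$ and $L$, and of every group containing $L$ as a closed normal subgroup with amenable quotient. If $f:L\to L'$ has dense image, then $\overline{f(F)}$ is the core of $L'$.

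By Weil restriction it suffices to consider the fields
$$k=\QQ_p\ \ (\text{with }\pi=p)\qquad\text{and}\qquad k=\FF_p((\pi)),$$
and until \S\ref{sec-appl} the letter $k$ denotes one of these. We put $k_m=k$ in the first case and $k_m=k^{p^m}$ in the second. For a cocharacter $\lambda$ of $\GL_n$ over $k$ let
$$U(\lambda)=\{g\in\GL_n(k):\lambda(t)g\lambda(t)^{-1}\to1\text{ as }t\to0\}.$$

\begin{defn}
A closed subgroup $E\subseteq\GL_n(k)$ is \emph{elementary} if there is a cocharacter $\lambda$ such that $\lambda(k^\times)\subseteq E$ and the groups $E^\pm=E\cap U(\lambda^{\pm1})$ generate a dense subgroup of $E$. A locally compact group $F$ is \emph{admissible} if there is a homomorphism $f:E\to F$ with dense image, where $E$ is elementary over some $k$.
\end{defn}

We may always replace $\lambda$ by a positive power. In an abelian, compact or discrete group, no non-trivial element has conjugates converging to $1$. So an admissible group has no non-trivial homomorphism to such a group. In particular it is topologically perfect.

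\begin{prop}\label{prop-core}
\begin{enumerate}
\item Admissible groups are exact, and they have no non-trivial homomorphisms to amenable groups.
\item If $\bH$ is an algebraic $k_m$-subgroup of the Weil restriction $R_{k/k_m}\GL_n$, then $\bH(k_m)\subseteq\GL_n(k)$ has an elementary core.
\item Every open subgroup of an admissible group has an admissible core.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop-main}
Let $F_1,\dots,F_s$ be admissible closed normal subgroups of $G$ which commute with each other and with $G_0$. If $G/\overline{G_0F_1\cdots F_s}$ satisfies BCC, then $G$ satisfies twisted BC.
\end{prop}

Whenever we apply Proposition \ref{prop-orbit}(ii), the group $G/N$ has a finite normal series whose factors are connected, admissible or compact. It is therefore exact by \cite{KW}.

\begin{proof}[Proof of Theorem \ref{thm-main}, assuming the three propositions]
By Proposition \ref{prop-core}, each $N_i$ has an admissible core $F_i$, which is normal in $G/G_0$. The group $\overline{N_1\cdots N_s}/\overline{F_1\cdots F_s}$ is amenable. By (E1) and (E2) it is enough to prove twisted BC under the following assumption:
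\begin{itemize}
\item[$(*)$] $G/G_0$ has commuting admissible closed normal subgroups $F_1,\dots,F_s$ whose product has cocompact closure.
\end{itemize}

We first reduce to the case where $G_0$ is a Lie group. Let $C$ be the maximal compact normal subgroup of $G_0$, so that $G_0/C$ is a Lie group. The spectrum of $\K\rtimes C$ is discrete. By Proposition \ref{prop-orbit} it suffices to treat $G'/C$ for open subgroups $G'$ of $G$.

Put $O=G'/G_0$. Let $P$ be the inverse image of $O$ in $\prod_iF_i$, and let $P_i$ be the projection of $P$ to $F_i$. The open subgroup $P_i$ has an admissible core $F_i'$. Since $F_i\cap O$ is open and normal in $P_i$, it contains $F_i'$. Hence $F_i'$ is the core of $F_i\cap O$, and it is normal in $O$. Moreover $P/\prod_iF_i'$ is amenable, and $P$ has dense image in the cocompact normal subgroup $O\cap\overline{F_1\cdots F_s}$ of $O$. So $O/\overline{F_1'\cdots F_s'}$ is amenable. After another use of (E2), we may assume that $(*)$ holds and that $G_0$ is a Lie group.

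These assumptions pass to $G_\omega$. By (E3) it therefore suffices to prove BC for $\CC$. An almost connected open subgroup of $G$ has arbitrarily small compact normal subgroups $C'$ with Lie quotient. For small $C'$ we have $C'\cap G_0=1$. Then $C'$ centralizes $G_0$, and $C'G_0$ is open. Thus $G_0Z_G(G_0)$ is an open normal subgroup of $G$. It contains the inverse image $L_i$ of $F_i$, because $F_i$ has no non-trivial discrete quotient. By $(*)$ it has finite index.

Put $A=Z(G_0)$ and $C_i=L_i\cap Z_G(G_0)$. Then $C_i/A\cong F_i$, and $[C_i,C_j]\subseteq A$ for $i\neq j$. The group $G$ acts on the Lie group $\widehat A$ through the finite group $G/G_0Z_G(G_0)$, so this action is regular. For every $\chi\in\widehat A$, the group $G_\chi/A$ with the subgroups $C_i/A$ satisfies the hypotheses of Proposition \ref{prop-main}. Now Proposition \ref{prop-orbit} completes the proof.
\end{proof}

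\section{Baum-Connes for fields over finite dimensional spaces}\label{sec-fields}

For continuous fields over simplicial complexes or totally disconnected spaces, the next lemma is in \cite[\S3]{CEN} and \cite[\S2]{ELN}. We need other base spaces, and a variant of their argument provides them.

\begin{lem}\label{lem-field}
Let $Y$ be a second countable locally compact Hausdorff space of finite dimension. Let an exact group $G$ act $C_0(Y)$-linearly on a $C_0(Y)$-algebra $A$. If $G$ satisfies BC for all fibres $A_y$, then it satisfies BC for $A$.
\end{lem}

\begin{proof}
For an exact group the assembly map is injective, and it is compatible with six-term sequences and inductive limits (see \cite[\S2]{ELN} and \cite[\S2]{CEN}). So its cokernel $\mathcal N_*(\cdot)$ has six-term exact sequences and commutes with inductive limits.

Embed the one-point compactification of $Y$ in a cube. Then $A$ becomes a $C([0,1]^d)$-algebra with fibres $A_y$ or $0$. Induction on $d$ reduces us to $d=1$. Let a closed interval $I$ be divided at a point $y$ into closed intervals $I_1,I_2$. If $J_j$ is the kernel of $A|_{I_j}\to A_y$, then $J_1\oplus J_2$ is the kernel of $A|_I\to A_y$. As $\mathcal N_*(A_y)=0$, restriction gives
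$$\mathcal N_*(A|_I)\cong\mathcal N_*(A|_{I_1})\oplus\mathcal N_*(A|_{I_2}).$$
By bisection, a non-zero element of $\mathcal N_*(A)$ would remain non-zero on nested intervals $I^{(j)}$ shrinking to a point $y$. This contradicts $\varinjlim\mathcal N_*(A|_{I^{(j)}})=\mathcal N_*(A_y)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-orbit}]
By regularity, $A$ has a transfinite composition series of invariant ideals whose subquotients are $C_0(Y/G)$-algebras, with $Y/G$ as in Lemma \ref{lem-field}. Each fibre is a type I algebra whose spectrum is one orbit $Gx$. It is induced from an action of $G_x$ on the compact operators, so $G$ satisfies BC for it \cite[\S2]{CEN}. Lemma \ref{lem-field} and transfinite induction give $\mathcal N_*(A)=0$. Part (ii) follows from (i) and Theorem \ref{thm-ext}.
\end{proof}

Let $X$ again be the spectrum of a type I algebra on which $G$ acts. By Glimm's theorem \cite{Gli}, the orbits are locally closed if and only if $X/G$ is $T_0$. In that case $G/G_x\to Gx$ is a homeomorphism, and every non-empty closed subset of $X/G$ has a non-empty relatively open Hausdorff subset.

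\begin{lem}\label{lem-regular}
Let $L$ be a cocompact closed normal subgroup of $G$ whose orbits in $X$ are locally closed. Then the $G$-orbits are locally closed, and $G_x/L_x$ is compact for all $x$. If $X$ is Hausdorff and totally disconnected, the action of $G$ is regular.
\end{lem}

\begin{proof}
Put $Z_x=\overline{Lx}$. By cocompactness, $\overline{Gx}=GZ_x$. If $\overline{Gx}=\overline{Gy}$, then $Z_x\subseteq gZ_y\subseteq g'Z_x$ for some $g,g'$. The elements $h\in G/L$ with $Z_x\subseteq hZ_x$ form a closed subsemigroup of a compact group, and hence a subgroup. Therefore $Z_x=Z_{gy}$. The orbits $Lx$ and $Lgy$ are open and dense in this set, so they coincide. Thus $X/G$ is $T_0$.

The subgroup $G_xL=\{g:gx\in Lx\}$ is locally closed, hence closed. So $G_x/L_x\cong G_xL/L$ is compact. For the last assertion, note that an open continuous Hausdorff image of a totally disconnected locally compact space has a base of compact open sets.
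\end{proof}

\section{The semi-simple case}\label{sec-semi}

From now on, a \emph{semi-simple group} means a quotient $S$ of a finite product $\widetilde S=\prod_i\bS_i(l_i)$ by a central subgroup. Here $l_i$ is a finite extension of some $k_m$, and $\bS_i$ is simply connected, absolutely almost simple and isotropic over $l_i$. The following facts are standard.
\begin{itemize}
\item[(S1)] $\bS_i(l_i)$ is not amenable, and its proper abstract normal subgroups are finite and central (Tits, Platonov; see \cite[Chapters I and II]{Mar}).
\item[(S2)] Its proper open subgroups are compact \cite{Pr}.
\item[(S3)] Its image under a homomorphism to a locally compact group is closed \cite{BG}.
\end{itemize}
Dividing out the images of the factors one at a time, we see that a homomorphism from $S$ with dense image is surjective. Its image is again semi-simple.

We use Lafforgue's results in the following form (see \cite[Chapters 1, 2 and 4]{Laf}, and \cite[\S4]{CEN} for a summary).

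\begin{thm}[Lafforgue]\label{thm-laf}
Let a unimodular group $G$ act properly and isometrically on a locally finite affine building. Let $K$ be the stabilizer of a vertex $o$, and put $d(g)=\operatorname{dist}(o,go)$. Suppose that there is a $K$-bi-invariant function $\phi:G\to(0,1]$ with
$$\phi(1)=1,\qquad\phi(g^{-1})=\phi(g),\qquad\int_K\phi(gcg')\,dc=\phi(g)\phi(g'),$$
such that $\phi\,(1+d)^{-t}\in L^2(G)$ for large $t$. Then $G$ satisfies BC for $\CC$.
\end{thm}

\begin{prop}\label{prop-semi}
If $G$ has a cocompact closed normal subgroup $S$ which is semi-simple, then $G$ satisfies twisted BC.
\end{prop}

\begin{proof}
By (E3) it suffices to apply Theorem \ref{thm-laf} to $G_\omega$. This group is unimodular, since its modular function factors through $G/S$.

The images in $S/Z(S)$ of the parahoric subgroups of $\widetilde S$ are the compact subgroups which contain the normalizer of a maximal pro-$p$ subgroup \cite[3.7]{Ti}. Every automorphism of $S$ permutes them. Hence $G_\omega$ acts on the building of $\widetilde S$. The action is isometric if the chambers of each irreducible factor are scaled to have diameter one. A vertex stabilizer is open and meets $S_\omega$ in a compact group, so it is compact. Thus the action is proper.

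Choose $o$ special. Its stabilizer in $\widetilde S$, and therefore also $K$, is transitive on the space $B$ of chambers at infinity. Let $\nu$ be the $K$-invariant probability measure on $B$. Since $K\cap gKg^{-1}$ has finitely many orbits in $B$, the measures $\nu$ and $g\nu$ are equivalent with bounded densities. Let $\rho$ be the resulting unitary representation on $L^2(B,\nu)$, and put $\phi(g)=\langle\rho(g)1,1\rangle$. The only $K$-fixed vectors are the constants, which gives the functional equation.

On $\widetilde S$ the function $\phi$ is Harish-Chandra's function $\Xi$. By \cite[Lemme II.1.5]{Wa}, $\phi\,(1+d)^{-t}$ is square integrable on $S_\omega K$ for large $t$. This subgroup has finite index, and $\phi(gh)\leq\|\rho(g^{-1})1\|_\infty\,\phi(h)$. So square integrability holds on the other cosets as well.
\end{proof}

\begin{prop}\label{prop-typeI}
Let $G$ act on $\K$. Let $S$ and $D$ be commuting closed normal subgroups such that $S$ is semi-simple and $\overline{SD}$ is cocompact. Then $\K\rtimes_rS$ is type I, the group $\overline{SD}$ acts trivially on its spectrum $X$, and the action of $G$ on $X$ is regular.
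\end{prop}

\begin{proof}
Let $S'$ be the closed commutator subgroup of $S_\omega$. It is normal in $G_\omega$, and $S_\omega=\TT S'$. By \cite{PR}, the order of $H^2(\bS_i(l_i),\TT)$ divides the number of roots of unity in $l_i$. Thus $S'$ is the quotient, by a finite central subgroup, of a finite central extension of $\widetilde S$ whose degree is not divisible by the characteristic. Each $l_i$ is isomorphic to a finite separable extension of $k$, so $\widetilde S$ is the group of $k$-points of a semi-simple algebraic group.

Bernstein's theory \cite{Be} applies to such covering groups (see \cite{FP}, and also \cite{BE}). It gives arbitrarily small compact open subgroups $C\subseteq S'$ such that the Hecke algebra $\mathcal H(S',C)$ is finitely generated and $\dim\sigma^C$ is bounded as $\sigma$ runs through the unitary dual of $S'$. In particular, $\K\rtimes_rS$ is type I.

The groups $S$ and $D$ act trivially on $X$. Points of $X$ are locally closed, so stabilizers are closed and $\overline{SD}$ acts trivially too. Some open subgroup of $G_\omega$ fixes a finite set of generators of $\mathcal H(S',C)$, and hence fixes every $\sigma$ with $\sigma^C\neq0$. So the $G$-orbits are finite. They are locally closed by Lemma \ref{lem-regular}.

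In a given non-empty closed invariant subset of $X$, choose a non-empty relatively open invariant set $Y_0$ with $Y_0/G$ Hausdorff. Choose $C$ such that $d=\max\{\dim\sigma^C:\sigma\in Y_0\}$ is positive. By lower semicontinuity, $O=\{\sigma\in Y_0:\dim\sigma^C=d\}$ is open in $Y_0$. It is a subspace of the space of $d$-dimensional irreducible representations of a $C^*$-algebra with finitely many generators, say $N$. So it embeds in $M_d(\CC)^N/\mathrm U(d)$, and it is metrizable and finite dimensional. Put $Y=GO$. The surjection $O\to Y/G$ is open and finite-to-one, so it does not raise dimension \cite[\S1.12]{En}.
\end{proof}

\section{Groups generated by contraction groups}\label{sec-contr}

In this section we attach an algebraic group to each elementary group, and we prove Proposition \ref{prop-core}.

For an integer $w\neq0$ put $k(w)=k_a$, where $p^a$ is the largest power of $p$ dividing $w$. The map $t\mapsto t^w$ is an open map $k^\times\to k(w)^\times$. Its values span $k(w)$ additively, since they span an open unbounded subring.

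\begin{lem}\label{lem-contr}
Let $M$ be a subgroup of $U(\lambda)$ normalized by $\lambda(k^\times)$. For all large $m$, the set $M$ is Zariski closed in the $k_m$-vector space $M_n(k)$.
\end{lem}

\begin{proof}
In characteristic $p$, call a map $k^N\to k^{N'}$ \emph{quasi-polynomial} if, for some $m$, it becomes polynomial when each variable is written as $x=\sum_{0\leq i<p^m}x_i^{p^m}\pi^i$. Addition and multiplication are polynomial in the coordinates $x_i$, so composites of quasi-polynomial maps are quasi-polynomial. Taking $p^m$-th powers shows that their zero sets are Zariski closed over $k_m$ for large $m$. If $\alpha:k^N\to k_a$ is $k_a$-linear, then $\alpha^{1/p^a}$ is quasi-polynomial. In characteristic zero, quasi-polynomial simply means polynomial.

Let $M_n(k)=\bigoplus_w\mathfrak g_w$ be the weight decomposition for conjugation by $\lambda$. For $w>0$ put $U_w=1+\bigoplus_{v\geq w}\mathfrak g_v$. The projection $\sigma_w:U_w\to\mathfrak g_w$ is a homomorphism with kernel $U_{w+1}$. The group $\mathfrak m_w=\sigma_w(M\cap U_w)$ is stable under all $t^w$, so it is a $k(w)$-subspace.

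Write $w=w_0P$, where $P$ is the $p$-part of $w$ in characteristic $p$ and $P=1$ otherwise. Choose distinct $b_0,\dots,b_{w_0}\in k$. Since $w_0\neq0$ in $k$, a Vandermonde system gives $c_j\in k$ with
$$\sum_jc_j(x+b_j)^{w_0}=x\qquad\text{for all }x.$$
Let $y$ run through a $k(w)$-basis of $\mathfrak m_w$. Choose $u_{y,j}\in M\cap U_w$ with $\sigma_w(u_{y,j})=c_j^Py$, and put
$$\Phi_y(x)=\prod_j\lambda(x+b_j)\,u_{y,j}\,\lambda(x+b_j)^{-1},$$
where a factor is $1$ if $x+b_j=0$. This is a polynomial map $k\to M\cap U_w$, and $\sigma_w(\Phi_y(x))=x^Py$.

Choose $k(w)$-linear forms $\alpha_y:\mathfrak g_w\to k(w)$ dual to the basis, and define the quasi-polynomial map
$$\Psi(u)=\Big(\prod_y\Phi_y\big(\alpha_y(\sigma_w(u))^{1/P}\big)\Big)^{-1}u.$$
An element $u\in U_w$ lies in $M$ if and only if $\Psi(u)\in M\cap U_{w+1}$. By descending induction on $w$, each $M\cap U_w$ is the zero set of a quasi-polynomial map.
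\end{proof}

\begin{lem}\label{lem-hull}
Let $E\subseteq\GL_n(k)$ be elementary, and let $\bH$ be its Zariski closure in $R_{k/k_m}\GL_n$. Then $\bH$ is smooth, connected and perfect. If $m$ is large, then $\bH(k_m)\cap U(\lambda^{\pm1})=E^\pm$.
\end{lem}

For such $m$ we call $\bH$ a \emph{hull} of $E$.

\begin{proof}
The group $\bH$ is smooth because its rational points are dense. It is connected and perfect because $E$ has no non-trivial finite or abelian quotients.

Let $C$ be a compact open subgroup of $E$ which is tidy for $\lambda(\pi)$ in the sense of Willis. By \cite[Proposition 3.16]{BW} we have $C\subseteq E^-C_0E^+$, where $C_0=\bigcap_{j\in\ZZ}\lambda(\pi)^jC\lambda(\pi)^{-j}$. The elements of $C_0$ have bounded conjugation orbits, so they lie in the centralizer $Z$ of $\lambda$ in $\GL_n(k)$.

For $u\in E^+$, the curve $t\mapsto\lambda(t)u\lambda(t)^{-1}$ lies in $C$ for small $t\in k_m$. Hence the Zariski closure of $C$ contains $E^+$. Likewise it contains $E^-$, so it equals $\bH$.

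The big cell $\Omega=U(\lambda^{-1})ZU(\lambda)$ is Zariski open and is isomorphic to the product of its three factors. By Lemma \ref{lem-contr}, $E^-ZE^+$ is Zariski closed in $\Omega$ over $k_m$ for large $m$. It contains $C$, so it contains $\bH(k_m)\cap\Omega$. The assertion follows.
\end{proof}

Now let $\bH$ be any smooth connected perfect linear algebraic group over $l=k_m$. Groups of $l$-points are denoted by the corresponding italic letters. Let $\bU$ be the $l$-unipotent radical, and let $q:\bH\to\bQ=\bH/\bU$ be the quotient map. In characteristic $p$ we have $[l:l^p]=p$. The classification of pseudo-reductive groups therefore gives the following (\cite[Theorems 5.1.1 and 10.2.1]{CGP}; see \cite[\S2.3]{Co} for the rational points of the exotic and non-reduced factors).

\begin{thm}[Conrad, Gabber, Prasad]\label{thm-cgp}
There are smooth connected perfect $l$-groups $\bQ_i$ and a quotient homomorphism $\iota:\widetilde\bQ=\prod_i\bQ_i\to\bQ$ with central kernel, such that each $Q_i$ is topologically isomorphic to $\bS_i(l_i)$ for a simply connected absolutely almost simple group $\bS_i$ over a finite extension $l_i$ of $l$.
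\end{thm}

As the kernel is central, $\bQ$ acts on each $\bQ_i$ by conjugation, and $\iota(\widetilde Q)$ contains $[Q,Q]$.

For a cocharacter $\mu$, or more generally an action of the multiplicative group, we use the subgroups $U_\bH(\mu^{\pm1})$ and $Z_\bH(\mu)$ of \cite[\S2.1]{CGP}. The groups $U_\bH(\mu^{\pm1})$ are split unipotent and are compatible with quotients. Multiplication identifies $U_\bH(\mu^{-1})\times Z_\bH(\mu)\times U_\bH(\mu)$ with a dense open subset of $\bH$. Let $H^\mu$ be the closed subgroup of $H$ generated by the $l$-points of $U_\bH(\mu^{\pm1})$.

\begin{lem}\label{lem-structure}
Let $I$ be the set of $i$ such that $\mu$ acts non-trivially on $\bQ_i$. Then $H^\mu$ is normal in $H$, we have $H=H^\mu Z_\bH(\mu)(l)$, and $q(H^\mu)=\iota(\prod_{i\in I}Q_i)$ is semi-simple. If $Q_i$ is compact for all $i\notin I$, then $H/H^\mu$ is amenable.
\end{lem}

\begin{proof}
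The $l$-points of the big cell are open and dense in $H$, so they generate $H$. This proves the first two assertions.

The same argument shows that the $l$-points of $U_{\bQ_i}(\mu^{\pm1})$ generate an abstract normal subgroup of $Q_i$. For $i\in I$ this subgroup is unbounded. So $\bS_i$ is isotropic, and the subgroup is all of $Q_i$ by (S1). The maps $U_{\widetilde\bQ}(\mu^{\pm1})\to U_\bQ(\mu^{\pm1})$ are isomorphisms. The maps $U_\bH(\mu^{\pm1})\to U_\bQ(\mu^{\pm1})$ have split unipotent kernels, so they are surjective on $l$-points. Since $\iota(\prod_{i\in I}Q_i)$ is closed by (S3), it equals $q(H^\mu)$.

Finally, $H^\mu U$ is closed and $H^\mu U/H^\mu$ is nilpotent. The quotient $H/H^\mu U$ is an open subgroup of $Q/q(H^\mu)$. Under the last hypothesis, this group has a compact normal subgroup with abelian quotient.
\end{proof}

If $\bH$ is a hull of $E$, then $E=H^\lambda$, and Zariski density forces $I$ to contain all indices. Therefore
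\begin{equation}\label{eq-hull}
E\text{ is normal in }H,\qquad H/E\text{ is amenable},\qquad E/(E\cap U)\cong q(E)=\iota(\widetilde Q),
\end{equation}
and the last group is semi-simple.

We also need a standard observation (compare \cite{Pr}). If $g$ is an $l$-point of a linear algebraic group, then some positive power of $g$ has the form
\begin{equation}\label{eq-power}
g^N=\mu(\varpi)\,c.
\end{equation}
Here $\varpi$ is a uniformizer of $l$, $\mu$ is a cocharacter, and $c$ commutes with $\mu$ and generates a relatively compact subgroup. Indeed, a power of $g$ lies in an $l$-torus, up to a commuting unipotent factor in characteristic zero. Modulo the maximal compact subgroup of the $l$-points of that torus, the elements $\mu(\varpi)$ form a subgroup of finite index. By \eqref{eq-power}, $g^{\pm1}$ and $\mu(\varpi)^{\pm1}$ have the same contraction groups.

\begin{proof}[Proof of Proposition \ref{prop-core}]
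(i) Let $f:E\to F$ have dense image. By \eqref{eq-hull} and (S3), $F$ has the nilpotent normal subgroup $\overline{f(E\cap U)}$ with semi-simple quotient. So $F$ is exact. If $F$ is amenable, then it is nilpotent and topologically perfect, hence trivial. Apply this to the closure of the image of a homomorphism to an amenable group.

(ii) Replace $\bH$ by the Zariski closure of $H$, then by its identity component, and then by the last term of its derived series. On points these steps pass to closed normal subgroups with finite or solvable quotient. So we may assume that $\bH$ is smooth, connected and perfect.

Let $\bT$ be a maximal split torus. Choose a cocharacter $\mu$ of $\bT$ which is orthogonal to no non-zero weight in $\Lie\bH$ or $\Lie\widetilde\bQ$. If $Q_i$ is not compact, then it has an element with non-trivial contraction group. By \eqref{eq-power}, $\bQ_i$ then has a non-central cocharacter. Since $q(\bT)$ is a maximal split torus of $\bQ$, and all such tori are conjugate \cite[\S C.2]{CGP}, the torus $\bT$ acts non-trivially on $\bQ_i$. So does $\mu$. By Lemma \ref{lem-structure}, $H/H^\mu$ is amenable.

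We have $Z_\bH(\mu)=Z_\bH(\bT)$, so $T$ has central image in $H/H^\mu$. By \cite[Theorem C.2.15]{CGP}, the non-zero weights of $\bT$ in $\Lie\bQ$ form a root system whose Weyl group is $\mathcal W=N_\bH(\bT)(l)/Z_\bH(\bT)(l)$. The cocharacter $\prod_{w\in\mathcal W}w\mu$ is orthogonal to all roots, so it is central in $\bQ$. As $\bQ$ is perfect, it is trivial. Since $(w\mu)(t)\equiv\mu(t)$ modulo $H^\mu$, we obtain $\mu(t)^{|\mathcal W|}\in H^\mu$ for all $t\in l^\times$.

On $l^\times$, the cocharacter $\mu$ is given by a cocharacter of $\GL_n$ over $k$. A positive power of the latter maps $k^\times$ into $H^\mu$. Thus $H^\mu$ is elementary, and by (i) it is the core of $H$.

(iii) It is enough to treat an open subgroup $O$ of an elementary group $E$. Let $\bH$ be a hull of $E$. Let $\widetilde O\subseteq\widetilde Q$ be the inverse image of $q(O)$, and put $J=\{j:Q_j\subseteq\widetilde O\}$. The open subgroup $\widetilde O\cap Q_i$ is normal in the projection of $\widetilde O$ to $Q_i$. By (S1) and (S2), this projection is compact for $i\notin J$.

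Choose $g\in O$ with $q(g)=\iota((g_j)_{j\in J})$, where each $g_j$ has a non-trivial contraction group in $Q_j$. Let $\mu$ be as in \eqref{eq-power}. The contraction groups of $g^{\pm1}$ in $H$ lie in $E$, because $E$ is closed and normal and contains $g$. They then lie in $O$, because $O$ is open in $E$ and contains $g$. Hence $H^\mu\subseteq O$, and $q(H^\mu)=\iota(\prod_{j\in J}Q_j)$. It follows that $O/H^\mu$ has a nilpotent normal subgroup with compact quotient.

Let $\bH_J$ be the inverse image of $\iota(\prod_{j\in J}\bQ_j)$ in $\bH$. Then $H_J/H^\mu$ is solvable. So the elementary core of $H_J$ given by (ii) lies in $H^\mu$. It is the core of $H^\mu$, and therefore of $O$.
\end{proof}

\section{The general case}\label{sec-general}

Let $E\subseteq\GL_n(k)$ be elementary with cocharacter $\lambda$. Let $\bE$ be its Zariski closure in $\GL_n(\bar k)$, a connected perfect group. Put
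$$U(E)=E\cap R_u(\bE),\qquad r(E)=\dim\bE/R_u(\bE).$$
Every normal subgroup of $E$ consisting of unipotent matrices lies in $U(E)$. So $E/U(E)$ is semi-simple by \eqref{eq-hull}.

Let $W$ be a non-trivial irreducible rational representation of $\bE$. In a basis it is given by formulas with coefficients in a finite extension $k'$ of $k$, so $E$ acts continuously on $W(k')$. We first show that the abstract $E$-module $W(k')$ remembers a linear structure.

\begin{lem}\label{lem-ring}
Let $\Lambda$ be the subring of $\operatorname{End}W(k')$ generated by $E$. For some $m$, the ring $\Lambda$ contains the scalars $k_m$ and is a finite dimensional semi-simple $k_m$-algebra. Every non-zero $\Lambda$-submodule of $W(k')$ contains a non-zero weight vector of positive weight for $\lambda$.
\end{lem}

\begin{proof}
By Burnside's theorem, $k'\Lambda=\operatorname{End}W(k')$. The weights of $\lambda$ are not all zero, since otherwise $E^\pm$ would act trivially. Their sum is zero, since $\bE$ is perfect. Let $w$ be the largest weight and $w'$ the smallest positive weight. Let $e_v$ be the projection onto the space of weight $v$.

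The group ring $R=\ZZ[k^\times\times k^\times]$ acts on $\operatorname{End}W(k')$ by $(s,t)b=\lambda(s)b\lambda(t)$, and it preserves $\Lambda$. On the block $e_v\operatorname{End}W(k')e_{v'}$ it acts through the ring homomorphism $\chi_{v,v'}:(s,t)\mapsto s^vt^{v'}$. The image of $\chi_{v,v'}$ is one of the fields $k_a$ if $(v,v')\neq(0,0)$, and it is countable otherwise. Let $k_m$ be the image of $\chi=\chi_{w,w'}$.

Suppose that $\ker\chi_{v,v'}\subseteq\ker\chi$. Then $(v,v')\neq(0,0)$, the kernels are equal, and $\chi_{v,v'}=\theta\circ\chi$ for a field isomorphism $\theta$. It is continuous, because $\chi:k^\times\times k^\times\to k_m^\times$ is open. From $\theta(\pi^w)=\pi^v$ and $\theta(\pi^{w'})=\pi^{v'}$ we get $v,v'>0$ and $vw'=v'w$. As $v\leq w$ and $v'\geq w'$, this forces $(v,v')=(w,w')$.

So the product of the kernels of all other $\chi_{v,v'}$ is not contained in the maximal ideal $\ker\chi$. Hence
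$$\Lambda\supseteq k_m\,e_w\Lambda e_{w'}\neq0.$$
Thus $\mathcal I=\{b\in\Lambda:k_mb\subseteq\Lambda\}$ is a non-zero ideal of $\Lambda$, and $k'\mathcal I=\operatorname{End}W(k')$. The finite dimensional $k_m$-algebra $\mathcal I$ therefore has no non-zero nilpotent ideal. So it is semi-simple and has a unit, which must be the identity operator. This gives $\mathcal I=\Lambda$.

A non-zero submodule $M$ spans $W(k')$ over $k'$. So $0\neq e_w\Lambda e_{w'}M\subseteq M$.
\end{proof}

\begin{defn}
A \emph{layer} for $E$ is an abstract $E$-module which embeds in a finite direct sum of modules $W(k')$ as above.
\end{defn}

By Lemma \ref{lem-ring}, a layer is a finite direct sum of non-trivial simple modules, each of which is a $k_m$-subspace of some $W(k')$. Submodules and quotients of layers are layers. We give a layer the topology defined by such a decomposition.

\begin{lem}\label{lem-layer}
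Let $M$ be a layer for $E$.
\begin{enumerate}
\item Every abstract module homomorphism from $M$ to a topological $E$-module is continuous. In particular, the topology of $M$ is independent of choices, and all submodules are closed.
\item The Pontryagin dual $\widehat M$ is a layer.
\item Every module homomorphism from $M$ to a locally compact $E$-module has closed image, and it is open onto its image.
\item The simple summands of $M$ can be made into finite dimensional $k$-vector spaces on which $E$ acts linearly and a positive power of $\lambda$ acts by a cocharacter.
\item Let $E'\subseteq E$ be elementary. Then $r(E')\leq r(E)$. If equality holds, then $U(E')\subseteq U(E)$ and $M$ is a layer for $E'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $M$ is simple. Let $v\in M$ be a non-zero vector of weight $w>0$, and let $\varphi$ be the homomorphism. Since $\varphi(t^wv)=\lambda(t)\varphi(v)$ and $t\mapsto t^w$ is open, $\varphi$ is continuous on $k(w)v$. For large $m$ this line contains $k_mv$, and $M$ is a direct sum of finitely many lines $g\,k_mv$ with $g\in E$. So $\varphi$ is continuous. Submodules are kernels of projections, hence closed.

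(ii) The dual of $W(k')$ is the contragredient module $W^*(k')$.

(iii) Let $A$ be the closure of the image. The injection $\widehat A\to\widehat M$ has closed image by (i) and (ii). By the open mapping theorem it is a closed embedding. Dually, $M\to A$ is a quotient map.

(iv) In characteristic zero there is nothing to prove. Otherwise let $x\in k$ act as $x^{p^m}$, and use the cocharacter $\lambda^{p^m}$.

(v) The map $\bE'\to\bE/R_u(\bE)$ has unipotent kernel, which gives the inequality. In the case of equality this map is surjective. Then $R_u(\bE')\subseteq R_u(\bE)$, and each $W$ remains non-trivial and irreducible for $\bE'$.
\end{proof}

The next result controls the orbits and stabilizers in the Mackey machine. The affine action in it is only assumed to be continuous, and this is what allows arbitrary twists.

\begin{prop}\label{prop-affine}
Let $X$ be a principal homogeneous space under a layer $M$. Let $E$ act continuously on $X$ by affine maps whose linear part is the given action on $M$.
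\begin{enumerate}
\item All orbits are locally closed, and each stabilizer $E_x$ has an elementary core $E'$.
\item Suppose that the action comes from a continuous action of a locally compact group $F$, through a homomorphism $f:E\to F$ with dense image. Then $F$ and $E$ have the same orbits, and $\overline{f(E')}$ is the core of $F_x$.
\end{enumerate}
\end{prop}

\begin{proof}
Regard $M$ as a $k$-vector space, of dimension $d$ say, and replace $\lambda$ by a power as in Lemma \ref{lem-layer}(iv). Let $\Gamma\cong E$ be the graph of the action. It is a closed subgroup of $\GL_n(k)\times\Aff(X)\subseteq\GL_{n+d+1}(k)$. We claim that $\Gamma$ is elementary.

Let $M^0$ be the space of weight zero. The element $\lambda(\pi)$ has a unique fixed point in $X/M^0$, and this point is fixed by $\lambda(k^\times)$. Choose an origin in $X$ above it. Then $\lambda(t)$ acts as
$$x\mapsto\lambda(t)x+h(t),$$
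where $h:k^\times\to M^0$ is a homomorphism. If $h=0$, then $\lambda$ lifts to a cocharacter with values in $\Gamma$. Its contraction groups are the graphs over $E^\pm$, and the claim follows. In characteristic $p$ we achieve $h=0$ by replacing $\lambda$ with $\lambda^p$.

For $k=\QQ_p$, the map $h$ vanishes automatically. Indeed, the graphs over $E^\pm$ consist of unipotent matrices, since they are contracted by conjugation. By Lemma \ref{lem-contr}, continuity and uniqueness of unipotent roots, they are unions of algebraic one-parameter subgroups. Finitely many of these give a dominant product map to the Zariski closure of $\Gamma$. So $\Gamma$ is open in the $k$-points of that closure. The closure therefore contains no non-trivial pure translation $(1,v)$. But it contains $(1,h(t))$, the unipotent Jordan component of the element above $\lambda(t)$. This proves the claim.

Let $\bH$ be a hull of $\Gamma$, with the notation of \S\ref{sec-contr}. It acts algebraically on $X$ over $l=k_m$. By Proposition \ref{prop-core}(ii), $H_x$ has an elementary core. This core lies in $\Gamma$, because $H/\Gamma$ is amenable. Hence it is the core of $\Gamma_x$. Its projection $E'\subseteq E$ is an elementary core of $E_x$.

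The simple summands of $M$ are irreducible representations of $\bH$ over $l$, so $\bU$ acts trivially on them. Thus $U$ acts on $X$ by translations, and these form a submodule $M_1$ of $M$. This submodule has no trivial quotient, so it is generated by the elements $\gamma v-v$ with $\gamma\in\Gamma$ and $v\in M_1$. Those translations come from $[\Gamma,U]\subseteq\Gamma\cap U$. Hence $\Gamma\cap U$ already gives all of $M_1$, and $\Gamma$ has the same orbits as $\Gamma U$.

By \eqref{eq-hull}, $\Gamma U$ is the image of the group of $l$-points of $\bH\times_\bQ\widetilde\bQ$. For an algebraic action over a local field, the orbits of the group of rational points are locally closed \cite[6.8 and 6.15]{BZ}. This proves (i).

For (ii), identify $\Gamma$ with $E$ and put $B=\overline{f(\Gamma\cap U)}$. By (S3), $F=f(E)B$. The group $B$ preserves each closed set $x+M_1$, so $Fx=Ex$. Let $g\in F_x$, and choose $e_j\in E$ with $f(e_j)\to g$. Then $e_jx\to x$. Since $E/E_x\to Ex$ is a homeomorphism, there are $e_j'\to1$ in $E$ with $e_j'x=e_jx$. Then $e_j'^{-1}e_j\in E_x$ and $f(e_j'^{-1}e_j)\to g$. So $f(E_x)$ is dense in $F_x$, and the assertion on cores follows.
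\end{proof}

We now define the quantity on which we induct. Let $f:E\to F$ have dense image. A \emph{series for $f$} is a chain
$$N_0\subseteq N_1\subseteq\dots\subseteq N_\ell=U(E)$$
of abstract normal subgroups of $E$ such that $f(N_0)=1$ and each $N_i/N_{i-1}$ is either central in $E/N_{i-1}$ or a layer. Let $\ell(f)$ be the least length of such a series.

To see that a series exists, choose a composition series of the $\bE$-module $\bar k^n$. Let $\mathfrak n$ be the associative algebra of matrices which map each term into the preceding one. Refine the filtration by powers of $\mathfrak n$ to a composition series $(\mathfrak n_i)$ for conjugation by $\bE$. All of this is defined over a finite extension $k'$. Put $N_i=U(E)\cap(1+\mathfrak n_i)$. Then $1+x\mapsto x$ embeds $N_i/N_{i-1}$ equivariantly in $(\mathfrak n_i/\mathfrak n_{i-1})(k')$.

Automorphisms of $F$ need not preserve a series. The next lemma replaces its first term by a subgroup which they do preserve.

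\begin{lem}\label{lem-char}
If $\ell(f)=0$, then $F$ is semi-simple. If $(N_i)$ is a series of length $\ell\geq1$, then $f(N_1)$ lies in a closed abelian subgroup $V$ of $F$, invariant under all automorphisms, such that either
\begin{itemize}
\item[(a)] $V$ is central and $\widehat V$ is totally disconnected, or
\item[(b)] $V$ is a layer.
\end{itemize}
\end{lem}

\begin{proof}
Put $R_i=\overline{f(N_i)}$. By (S3), $F/R_\ell$ is semi-simple, which gives the first assertion. Let $R_{\ell+1}/R_\ell$ be its finite centre. By Lemma \ref{lem-layer}(iii), each $R_i/R_{i-1}$ is central or a layer. By (S1), every abelian normal subgroup of $F$ lies in $R_{\ell+1}$.

Suppose that $N_1/N_0$ is central, and put $V=Z(F)$. A unipotent matrix over $k$ generates a relatively compact subgroup. Hence the compact elements are dense in each abelian group $R_i/R_{i-1}$, and these groups are locally elliptic. So is $R_{\ell+1}$, because this property passes to extensions \cite[\S4.D]{CH}. Thus $V$ is a union of compact subgroups, and $\widehat V$ is totally disconnected.

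Suppose now that $N_1/N_0$ is a layer. Let $\mathcal M$ be the set of minimal non-trivial closed normal subgroups of $F$ which are abelian and not central. By Lemma \ref{lem-layer}(iii), it contains the simple summands of $f(N_1)$.

Given $M\in\mathcal M$, take the least $i$ with $M\cap R_i\neq1$. Then $M\subseteq R_i$, and $M$ embeds in $R_i/R_{i-1}$. This factor cannot be central, so $M$ is a layer. Distinct members of $\mathcal M$ commute, so their finite products are layers too. The length of such a product is at most the sum of the lengths of the layers among the $R_i/R_{i-1}$. Hence the group $V$ generated by all of $\mathcal M$ is a layer. By Lemma \ref{lem-layer}(iii), applied to $V\to\overline V$, it is closed in $F$ and carries its canonical topology.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-main}]
For $s=0$ this is \cite[Theorem 1.2]{CEN}. For $s\geq1$ put $F=F_1$, and choose $f:E\to F$ with dense image. We use lexicographic induction on
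$$(s,\ r(E),\ \ell(f)).$$
Put $D=\overline{G_0F_2\cdots F_s}$ and $L=\overline{FD}$. By (E2) we may assume that $G/L$ is compact. Fix an action of $G$ on $\K$.

Suppose first that $\ell(f)=0$, so that $F$ is semi-simple. By Propositions \ref{prop-semi} and \ref{prop-typeI} we may apply Proposition \ref{prop-orbit}(ii) with $N=F$, provided that the groups $G_x/F$ satisfy twisted BC. Each $G_x$ contains $L$. So $G_x/F$, with the closures of the images of $F_2,\dots,F_s$, satisfies our hypotheses with $s-1$ subgroups. The induction hypothesis finishes this case.

Suppose now that $\ell(f)\geq1$. Choose a series $(N_i)$ of minimal length, and let $V$ be as in Lemma \ref{lem-char}. It is normal in $G$, and its compact extensions are amenable.

We describe the spectrum $X$ of $\K\rtimes V$. The commutator in $V_\omega$ is a $G$-invariant bicharacter on $V$. Let $V_0$ be its radical. In case (a) we have $V_0=V$, because $V_\omega$ is central in $F_\omega$. In case (b), $V_0$ is a layer, and the induced map $V/V_0\to\widehat{V/V_0}$ is injective with dense image. By Lemma \ref{lem-layer} it is a topological isomorphism.

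In both cases it follows from \cite{BK} that $\K\rtimes V$ is type I, and that $X$ is the space of characters of $(V_0)_\omega$ extending the fixed character of $\TT$. This is a principal homogeneous space under $\widehat{V_0}$, so it is Hausdorff and totally disconnected. The group $G$ acts on it by conjugation, and $D$ acts trivially.

In case (a), $L$ acts trivially on $X$, and we put $E'=E$. In case (b) we apply Proposition \ref{prop-affine} to the layer $\widehat{V_0}$, once for $E\to F$ and once for $E\to L/D$. In either case the $L$-orbits are locally closed, and for each $x\in X$ there is an elementary subgroup $E'\subseteq E$ such that
$$F'=\overline{f(E')}\ \text{ is the core of }F_x,\qquad L_x/\overline{F'D}\ \text{ is amenable}.$$
As $F_x$ is normal in $G_x$, so is its core $F'$. By Lemma \ref{lem-regular}, the action of $G$ is regular and $G_x/L_x$ is compact. Hence $G_x/\overline{F'D}$ is amenable.

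The identity component of $G_x/V$ is the closure of the image of $G_0$. So $G_x/V$, with the closures of the images of $F',F_2,\dots,F_s$, satisfies the hypotheses of the proposition. Let $f'$ be the induced homomorphism from $E'$ to the first of these subgroups.

By Lemma \ref{lem-layer}(v), $r(E')\leq r(E)$. If equality holds, the same lemma shows that
$$N_1\cap U(E')\subseteq\dots\subseteq N_{\ell(f)}\cap U(E')=U(E')$$
is a series for $f'$, because $f(N_1)\subseteq V$. Then $\ell(f')<\ell(f)$. In both cases $G_x/V$ satisfies twisted BC by induction. Proposition \ref{prop-orbit}(ii) now shows that $G$ satisfies BC for $\K$.
\end{proof}

This completes the proof of Theorem \ref{thm-main}.

\section{Local fields, adeles and varieties}\label{sec-appl}

\begin{proof}[Proof of Theorem \ref{thm-alg}]
If $k$ is archimedean, then $\bH(k)$ is almost connected, and we take $s=0$ in Theorem \ref{thm-main}. Otherwise we take $s=1$ and $N_1=\bH(k)$.
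\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-adeles}]
The group $\bH(\mathbb A)$ is the increasing union of open subgroups
$$G_\Sigma=\prod_{v\in\Sigma}\bH(k_v)\times\prod_{v\notin\Sigma}C_v.$$
Here $k_v$ denotes the completion at $v$, $\Sigma$ is a finite set of places containing the archimedean ones, and the groups $C_v$ are compact. The non-archimedean factors with $v\in\Sigma$ are commuting normal subgroups of $G_\Sigma/(G_\Sigma)_0$ with cocompact product. So $G_\Sigma$ satisfies twisted BC by Theorem \ref{thm-main}. For a fixed coefficient algebra, BC passes to increasing unions of open subgroups \cite[Theorem 1.1]{BMP}.
\end{proof}

Since Theorem \ref{thm-alg} covers all algebraic subgroups and all twists, it also gives the conjecture for a larger class of coefficients.

\begin{cor}
Let a linear algebraic group $\bH$ over a non-archimedean local field $k$ act on a $k$-variety $\mathbf X$. Let $A$ be a type I algebra with an action of $\bH(k)$ whose spectrum is equivariantly homeomorphic to an invariant locally closed subset of $\mathbf X(k)$. Then $\bH(k)$ satisfies BC for $A$. In particular, this holds for $A=C_0(\mathbf X(k))$.
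\end{cor}

\begin{proof}
The group $\bH(k)$ is exact. Its orbits are locally closed by \cite{BZ}, so the action is regular by Lemma \ref{lem-regular}. The stabilizers are groups of rational points of algebraic groups. Apply Theorem \ref{thm-alg} and Proposition \ref{prop-orbit}(i).
\end{proof}

\end{document}
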